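\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Blow-up with bounded kinetic energy]{Blow-up with Bounded Kinetic Energy for Defocusing and Saturated NLS: The Full Range $s_c>\sqrt d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the nonlinear Schr\"odinger equation with a defocusing energy-supercritical power $p$, with or without the focusing energy-critical term that causes collapse in the upper energy cone. The defocusing power keeps the kinetic energy bounded. We prove that it does not prevent blow-up. For every $d\ge5$, every real $p$ with critical regularity $s_c>\sqrt d$, and every $m$, there are radial $H^m$ data, arbitrarily small in $H^1$, whose solutions blow up in finite time. For the purely defocusing equation on $\R^d$, blow-up was to our knowledge known for only seven pairs $(d,p)$, in each case with numerical input. Our result covers the whole range singled out by Merle, Rapha\"el, Rodnianski and Szeftel, including every odd power in dimensions $d\ge8$, and the proof uses no computer. The data have arbitrarily high but finite regularity.
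\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}\tag{NLS}
(i\partial_t+\Delta)u=|u|^{p-1}u-\lambda|u|^{\frac4{d-2}}u,\qquad (t,x)\in\R\times\R^d,
\end{equation}
where $d\ge3$, $\lambda\in\R$ and $p>1+\frac4{d-2}$. The flow conserves the mass $\|u\|_{L^2}^2$ and the energy
\[
E(u)=\int_{\R^d}\tfrac12|\nabla u|^2+\tfrac1{p+1}|u|^{p+1}-\lambda\tfrac{d-2}{2d}|u|^{\frac{2d}{d-2}}\,dx .
\]
A \emph{solution} on an interval $I$ is a function $u\in C(I;H^m)$, with $m>d/2$, that satisfies Duhamel's formula in $L^2$. It is bounded on compact subintervals, so an $L^2$ estimate shows that it is determined by its initial value. It \emph{blows up} at $T$ if $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$.

If the power $p$ is removed and $\lambda=1$, we obtain the focusing energy-critical equation. Below the energy of its ground state $W$, the phase space splits into the lower cone $\|\nabla u\|_{L^2}<\|\nabla W\|_{L^2}$ and the upper cone $\|\nabla u\|_{L^2}>\|\nabla W\|_{L^2}$. Scattering in the lower cone is due to Kenig and Merle \cite{KM} for radial data in dimensions $3,4,5$, and to Killip and Vi\c{s}an \cite{KV} for $d\ge5$. In the interior of the upper cone, Ma, Miao, Yang, Zhang and Zheng \cite{MMYZZ} recently proved that every radial $\dot H^1$ solution blows up in finite time. For $d\ge5$ they also showed, without symmetry, that the kinetic energy has a limit superior above an explicit level at both ends of the lifespan.

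The usual way to arrest such a collapse is to \emph{saturate} the nonlinearity by a defocusing higher power, as in \eqref{NLS}. Since $2<\frac{2d}{d-2}<p+1$, the mass and the energy then bound the kinetic energy throughout the lifespan. However, the added power is energy-supercritical:
\[
s_c:=\tfrac d2-\tfrac2{p-1}>1 .
\]
Whether it yields global solutions is therefore a form of Bourgain's problem \cite{Bo} for the defocusing equation, which is the case $\lambda=0$. Tao \cite{Tao} constructed blow-up for defocusing systems. For the scalar equation on $\R^d$, the state of the art is as follows.

\begin{theorem}[Known results on the defocusing equation, \cite{MRRS,BCGS}]\label{thm:known}
Let $\lambda=0$. There are smooth radial data that blow up in finite time if
\begin{enumerate}
\item[(i)] $(d,p)\in\{(5,9),(6,5),(8,3),(9,3)\}$, or
\item[(ii)] $(d,p)\in\{(3,27),(4,9),(5,7)\}$.
\end{enumerate}
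\end{theorem}

Part (ii), due to Buck, Carballeira, G\'omez-Serrano and Shi, is a computer-assisted construction of self-similar solutions. There are also non-radial examples for $(d,p)=(8,3)$ \cite{CGSS}, and stable self-similar blow-up on the twelve-dimensional torus for a sufficiently large odd power \cite{OAI}.

Part (i) is the theorem of Merle, Rapha\"el, Rodnianski and Szeftel. Their solutions follow an imploding solution of the compressible Euler equations at the length scale $(T-t)^{1/r}$. Dispersion is negligible when $r>2$, and the Euler profiles have
\[
r<r_*:=\frac{d+\ell}{\ell+\sqrt d},\qquad\text{where }\ \ell:=\frac4{p-1}.
\]
The mechanism therefore requires $r_*>2$, that is, $s_c>\sqrt d$. Their proof needs a $C^\infty$ profile. Such profiles occur only at special values of $r$, and their construction in \cite{MRRS1} relies on a non-degeneracy condition that is checked numerically, case by case.

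Our main result is that blow-up occurs in the whole of this range, for all real powers, and for a continuum of speeds.

\begin{theorem}[Blow-up in the range $s_c>\sqrt d$]\label{thm:main}
Let $d\ge5$, $\lambda\in\R$ and
\begin{equation}\label{hyp}
p>1+\frac4{d-2\sqrt d}.
\end{equation}
For every integer $m>d/2$ there is $r_m\in(2,r_*)$ with the following property. For all $r\in(r_m,r_*)$ and $\eta>0$, there are $T\in(0,\infty)$ and a radial solution $u\in C([0,T);H^m)$ of \eqref{NLS} such that:
\begin{enumerate}
\item[(i)] $|x|^mu(0)\in L^2$, $\|u(0)\|_{H^1}\le\eta$, and $\sup_{t<T}\|u(t)\|_{H^1}<\infty$.
\item[(ii)] There is a continuous function $P(y)\sim\jb y^{-\frac{2(r-1)}{p-1}}$ for which
\[
\lim_{t\uparrow T}\ \sup_{y\in\R^d}\Bigl|(T-t)^{\frac2{p-1}(1-\frac1r)}\bigl|u\bigl(t,(T-t)^{\frac1r}y\bigr)\bigr|-P(y)\Bigr|=0 .
\]
\item[(iii)] $u$ blows up at $T$, and $\|u(t)\|_{\dot H^{s_c}}\gtrsim(T-t)^{-\frac2{p-1}(1-\frac2r)}$ as $t\uparrow T$.
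\end{enumerate}
\end{theorem}

For $\lambda=1$ and small $\eta$, these data lie in the interior of the lower cone, where the unsaturated equation scatters. Thus saturation does not restore global regularity, and it even creates blow-up below the ground state. For $\lambda=0$ and algebraic nonlinearities, we obtain the following.

\begin{corollary}[Odd powers]\label{cor:odd}
Let $\lambda=0$ and let $p\ge3$ be an odd integer. Suppose that $d\ge8$, or that $d\in\{6,7\}$ and $p\ge5$, or that $d=5$ and $p\ge9$. Then \eqref{NLS} is not globally well-posed in $H^s(\R^d)$ for any $s\ge s_c$.
\end{corollary}

Together with Theorem~\ref{thm:known}, this leaves four odd cases undecided in dimensions $d\ge5$, namely $(5,3)$, $(5,5)$, $(6,3)$ and $(7,3)$.

\begin{remark}
Unlike Theorem~\ref{thm:known}, our construction does not produce $C^\infty$ data: the solution depends on $m$. We prove no stability statement, and we say nothing about the range $1<s_c\le\sqrt d$ or about the unsaturated energy-critical equation.
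\end{remark}

\subsection*{Outline of the proof}
We reverse time, place the singularity at $t=0$, and solve away from it.

The Euler profile has to cross a sonic point, where in general it has only finitely many derivatives. As $r\uparrow r_*$, the number of derivatives tends to infinity. This degeneration, like the Euler mechanism itself, is taken from \cite{MRRS,MRRS1}, and the phase plane goes back to Guderley \cite{Gu}. We give a short self-contained construction of these profiles. It shows in addition that the gradient of the velocity stays bounded as $r\uparrow r_*$.

The main new observation is that this uniform bound makes a smooth profile unnecessary. The linearized Schr\"odinger flow grows at most like a power of $t$, and the exponent depends only on the gradient of the velocity. It is therefore fixed as $r\uparrow r_*$. On the other hand, a profile with many derivatives can be corrected to an approximate solution with error $O(t^n)$, where $n\to\infty$ as $r\uparrow r_*$. No solvability condition arises, because every solution of the linearized profile equation is highly regular at the sonic point. For $r$ close to $r_*$ the accuracy beats the growth, and a contraction argument gives an exact solution.

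Solving away from the singular time goes back to Merle \cite{Me}. Shao, Wei and Zhang \cite{SWZ} combined it with a high-order expansion about a smooth fluid profile for the defocusing wave equation. Our energy is the linearized modulated energy of semiclassical analysis, see Chiron and Rousset \cite{CR}. Non-integer powers are handled by a nonvanishing tail, an idea of Cazenave and Naumkin \cite{CN}.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} fixes notation and records the hydrodynamical form of the equation. The Euler profiles are constructed in Section~\ref{sec:profile} and corrected in Section~\ref{sec:approx}. Section~\ref{sec:energy} contains the energy estimates and the proof of Theorem~\ref{thm:main}. Appendix~\ref{app} proves an elementary lemma on singular ordinary differential equations.

\section{Preliminaries and hydrodynamical identities}\label{sec:prelim}

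\subsection{Notation}
We assume \eqref{hyp} throughout, so that $\ell<d-2\sqrt d$ and $r_*>2$. We put $\theta=\ell/(d-2)\in(0,1)$. Until the last step of Section~\ref{sec:energy} we assume $|\lambda|\le1$. Implicit constants may depend on $d$, $p$, $r$ and the integers fixed in the argument, but not on $t$, $x$ or $\lambda$. The constants $C_0$ and $C_1$ below depend only on $d$ and $p$.

For $0<t\le1$ we write
\[
y=t^{-1/r}x,\qquad Z=|y|,\qquad \varrho=\min\{1,\,t^{1/r}+|x|\}.
\]
A prime denotes $Z\partial_Z$. The class $S^a_k$ consists of the radial functions $G\in C^k(\R^d)$ that are analytic in $Z^2$ near the origin and satisfy $|\partial_y^\beta G|\lesssim\jb y^{a-|\beta|}$ for $|\beta|\le k$. For a function of $(t,x)$, the notation $G=O_k(\omega)$ means that $\partial_x^\beta G$ is continuous and
\[
|\partial_x^\beta G|\lesssim\omega\,(\varrho\jb x)^{-|\beta|},\qquad|\beta|\le k .
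\]
If $G\in S_k^a$, then $t^{a/r}G(y)=O_k(\varrho^a)$ on $\{|x|\le2\}$.

We also use the spaces $X_J$ with norm
\[
\|G\|_{X_J}=\sum_{|\beta|+2|\gamma|\le J}\|x^\gamma\partial^\beta G\|_{H^1}.
\]
Since $xe^{it\Delta}=e^{it\Delta}(x-2it\nabla)$, the free flow is a strongly continuous group on $X_J$.

\subsection{The hydrodynamical form}
Let $F(u)$ denote the right-hand side of \eqref{NLS}. For real $\phi$ and $L$, put $U=e^{L/2+i\phi}$ and $f=|U|^{p-1}=e^{2L/\ell}$. Then
\begin{equation}\label{res}
(i\partial_t+\Delta)U-F(U)=RU,\qquad R=-R_1+\tfrac i2R_2,
\end{equation}
where
\begin{equation}\label{R12}
\begin{aligned}
R_1&=\partial_t\phi+|\nabla\phi|^2+f-\lambda f^\theta-\tfrac12\Delta L-\tfrac14|\nabla L|^2,\\
R_2&=\partial_tL+2\nabla\phi\cdot\nabla L+2\Delta\phi .
\end{aligned}
\end{equation}
Substitute
\begin{equation}\label{ansatz}
\phi=t^{\frac2r-1}\widetilde\Phi(t,y),\qquad L=-\ell\bigl(1-\tfrac1r\bigr)\log t+\widetilde L(t,y).
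\end{equation}
With spatial derivatives now taken in $y$, we find
\begin{equation}\label{Rss}
\begin{aligned}
t^{2-\frac2r}R_1&=\bigl(t\partial_t-1+\tfrac2r-\tfrac1ry\cdot\nabla\bigr)\widetilde\Phi+|\nabla\widetilde\Phi|^2+e^{2\widetilde L/\ell}\\
&\qquad-t^{\mu_1}\bigl(\tfrac12\Delta\widetilde L+\tfrac14|\nabla\widetilde L|^2\bigr)-\lambda t^{\mu_2}e^{2\theta\widetilde L/\ell},\\
tR_2&=-\ell\bigl(1-\tfrac1r\bigr)+\bigl(t\partial_t-\tfrac1ry\cdot\nabla\bigr)\widetilde L+2\nabla\widetilde\Phi\cdot\nabla\widetilde L+2\Delta\widetilde\Phi,
\end{aligned}
\end{equation}
where $\mu_1=2-\frac4r$ and $\mu_2=(2-\frac2r)(1-\theta)$. For $r$ near $r_*$,
\begin{equation}\label{mu}
\min\{\mu_1,\mu_2\}>1-\tfrac2r>0 .
\end{equation}
This is clear for $\mu_1$. For $\mu_2$ and $r=r_*$, it reads
\[
\frac{2(d-\sqrt d)}{d-2}\,(d-2-\ell)>d-2\sqrt d-\ell,
\]
which holds because $2(d-\sqrt d)>d-2$ and $\sqrt d>1$.

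\section{Euler profiles near the limiting speed}\label{sec:profile}

In this section, we solve \eqref{Rss} to leading order as $t\to0$. Define
\begin{gather*}
w_0=\frac{\ell(r-1)}d,\qquad w_2=\frac{\ell r}{d+\ell},\qquad D=\sigma^2-(1-w)^2,\\
\Pi(w)=w(r-w)-d(1-w)(w-w_0),\qquad h(w,\xi)=(1-w)\xi-d(w-w_0).
\end{gather*}
We look for functions $w$, $\xi$ and $\sigma>0$ of $Z$ such that
\begin{equation}\label{sys}
w'=h(w,\xi),\qquad\sigma'=\sigma\Bigl(\frac\xi\ell-1\Bigr),\qquad D\,\xi=\Pi(w).
\end{equation}
Given a solution, set
\begin{equation}\label{defprof}
f_0=e^{2L_0/\ell}=\frac{\ell Z^2\sigma^2}{4r^2},\qquad\Phi_0=\frac{Z^2(w^2-2w+\ell\sigma^2)}{4r(r-2)}.
\end{equation}
Differentiating and using \eqref{sys} gives
\begin{equation}\label{derprof}
L_0'=\xi,\qquad\Phi_0'=\frac{Z^2}{2r}\Bigl(w+\frac{D\xi-\Pi}{r-2}\Bigr)=\frac{Z^2w}{2r}.
\end{equation}
It follows that $(\widetilde\Phi,\widetilde L)=(\Phi_0,L_0)$ cancels the terms of order $t^0$ in \eqref{Rss}. Indeed, the first equation becomes the definition of $\Phi_0$, and the second becomes $w'=h$.

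We first locate the sonic point.

\begin{lemma}\label{lem:Pi}
For $r<r_*$ close to $r_*$, the polynomial $\Pi$ has exactly one zero $w_1$ in $(-\infty,w_2]$, and
\[
0<w_0<w_1<w_2\le1-c,\qquad \Pi_w\le-c\ \text{ on }(-\infty,w_2],
\]
with $c=c(d,p)>0$. Moreover, $h(w_2,\ell)=0$, and $w_2-w_1\to0$ as $r\uparrow r_*$.
\end{lemma}

\begin{proof}
We have $d(w_2-w_0)=\ell(1-w_2)$, which is the identity $h(w_2,\ell)=0$. At $r=r_*$ we have $w_2=\ell/(\ell+\sqrt d)<1$, so $w_0<w_2<1$ near $r_*$. Next,
\[
\Pi(w_0)=w_0(r-w_0)>0,\qquad\Pi(w_2)=\frac{\ell\bigl[dr^2-(d+\ell-\ell r)^2\bigr]}{(d+\ell)^2}.
\]
The last quantity is negative for $r<r_*$ and vanishes at $r_*$. The quadratic $\Pi$ is convex, and the product of its roots is $dw_0/(d-1)$. At $r=r_*$ its second root is therefore $\sqrt d/(\sqrt d+1)$, which exceeds $w_2$ because $\ell<d$. The lemma follows by continuity in $r$.
\end{proof}

\begin{proposition}[Profiles]\label{prop:profile}
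There is $C_0=C_0(d,p)$ with the following property. Given $k\ge2$, for all $r<r_*$ sufficiently close to $r_*$, system \eqref{sys} has a solution on $(0,\infty)$ such that:
\begin{enumerate}
\item[(i)] $w\in S_k^{-r}$, $\xi\in S_k^0$, $\Phi_0\in S_k^{2-r}$, $f_0\in S_k^{2-2r}$, and $f_0\sim\jb y^{2-2r}$.
\item[(ii)] $|\nabla^2\Phi_0|\le C_0$.
\item[(iii)] $D$ vanishes at exactly one point $Z_1$. There $w=w_1$, $w'>0$, $\xi>0$ and $D'<0$. Moreover, $D'(Z_1)\to0$ as $r\uparrow r_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a trapping region.} For $\xi>0$, the third equation in \eqref{sys} gives $\sigma^2=(1-w)^2+\Pi/\xi$. Regard $\sigma^2$ as this function of $(w,\xi)$, and put
\[
Q=\bigl(\Pi_w-2(1-w)\xi\bigr)h+2\sigma^2\xi\Bigl(1-\frac\xi\ell\Bigr).
\]
Differentiating $D\xi=\Pi$ shows that, where $\Pi\ne0$ and $\sigma^2>0$, system \eqref{sys} is equivalent to $w'=h$, $\Pi\xi'=\xi Q$. Let a dot denote the derivative $\Pi\,Z\partial_Z$. We obtain the polynomial system
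\begin{equation}\label{desing}
\dot w=\Pi h,\qquad\dot\xi=\xi Q .
\end{equation}
Consider the curved triangle
\[
\mathcal T=\Bigl\{w_0<w<w_2,\quad\frac{d(w-w_0)}{1-w}<\xi<\ell\Bigr\}.
\]
In $\mathcal T$ we have $h>0$, and $h=0$ on its lower side. Also $\sigma^2>0$ in $\mathcal T$ and on its open lower side. This is clear for $w\le w_1$, while for $w>w_1$ we have $\sigma^2\ge\frac{w(1-w)(r-w)}{d(w-w_0)}$.

On the lower side, $\dot w=0$ and $Q>0$. On the upper side $\xi=\ell$, we have $Q<0$ by Lemma~\ref{lem:Pi}. Inside $\mathcal T$, the variable $w$ moves monotonically toward the invariant line $w=w_1$. Hence every orbit of \eqref{desing} that starts in $\mathcal T$, or on its open lower side, stays in $\mathcal T$.

Along such an orbit $w\to w_1$. Otherwise the limit set would be a point of the open lower side, which contains no equilibrium. On the line $w=w_1$, the function $Q$ is a quadratic polynomial in $\xi$. It is positive at the lower side and negative at the upper side, so it has exactly one zero $\xi_1$ between them. Thus the orbit converges to $(w_1,\xi_1)$. Since $h(w_1,\xi_1)>0$ and $w'=h$, it does so at a finite value of $\log Z$.

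\emph{Step 2: the interior solution.} In the variables $w$ and $\varsigma=\sigma^{-2}$, system \eqref{sys} becomes
\[
w'=h(w,\xi),\qquad\varsigma'=2\varsigma\Bigl(1-\frac\xi\ell\Bigr),\qquad\xi=\frac{\varsigma\,\Pi(w)}{1-\varsigma(1-w)^2}.
\]
This system is analytic near $(w_0,0)$, which is a saddle with eigenvalues $-d$ and $2$. Its unstable manifold gives a solution that is analytic in $Z^2$ and satisfies
\[
\varsigma=Z^2+O(Z^4),\qquad\xi=\Pi(w_0)Z^2+O(Z^4),\qquad w=w_0+\frac{(1-w_0)\Pi(w_0)}{d+2}Z^2+O(Z^4).
\]
For small $Z>0$ it lies in $\mathcal T\cap\{w<w_1\}$. By Step 1, it reaches $(w_1,\xi_1)$ at some $Z=Z_1$, and $D>0$ on $(0,Z_1)$.

\emph{Step 3: crossing the sonic point.} Choose a point $(\bar w,\bar\xi)$ on the lower side of $\mathcal T$ with $w_1<\bar w<w_2$. Its orbit under \eqref{desing} converges to $(w_1,\xi_1)$, with $Z$ decreasing because $\Pi<0$. After rescaling $Z$, this gives a solution on an interval $(Z_1,\bar Z]$, where $D<0$. We join it to the interior solution.

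Near the junction, $\xi$ is a function of $z=w-w_1$, and
\[
z\,\xi_z=\frac z{\Pi}\cdot\frac{\xi Q}h .
\]
The right-hand side is smooth near $(0,\xi_1)$. Its $\xi$-derivative at that point is
\[
\kappa=\frac{\xi\,\partial_\xi Q}{\Pi_w\,h}\,(w_1,\xi_1).
\]
As $r\uparrow r_*$, the point $(w_1,\xi_1)$ approaches the vertex $(w_2,\ell)$ of $\mathcal T$. Hence $h(w_1,\xi_1)\to0^+$, while
\[
\partial_\xi Q(w_1,\xi_1)=\bigl(\Pi_w-2\ell(1-w_1)\bigr)(1-w_1)-2(1-w_1)^2+o(1)
\]
stays negative and away from zero. Therefore $\kappa\to+\infty$. By Lemma~\ref{lem:ode}(ii), $\xi$ is a $C^k$ function of $w$ once $r$ is close enough to $r_*$. Since $w'=h>0$, the functions $w,\xi,\sigma$ are $C^k$ in $Z$ across $Z_1$. Finally, $D=\Pi/\xi$ gives
\[
D'(Z_1)=\frac{\Pi_w(w_1)\,h(w_1,\xi_1)}{\xi_1},
\]
which is negative and tends to zero.

\emph{Step 4: the exterior solution.} Let $\bar\sigma=\sigma(\bar Z)$, so that $\bar\sigma<1-\bar w$. For $Z\ge\bar Z$ we use the variables $(w,\sigma)$ in the rectangle
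\[
\mathcal S=[-d,\bar w]\times(0,\bar\sigma].
\]
On its closure $D<0$, and
\begin{equation}\label{ext}
\xi=\frac{-\Pi(w)}{(1-w)^2-\sigma^2},\qquad w'=\frac{d(w-w_0)\sigma^2-w(1-w)(r-w)}{(1-w)^2-\sigma^2}.
\end{equation}
For $w\ge w_1$, the function $\xi$ is nondecreasing in both variables, so $0\le\xi\le\bar\xi<\ell$. For $w\le w_1$, the denominator is at least $(w_1-w)(1-w_1)$, so $-C(d,p)\le\xi\le0$. In particular,
\[
\sigma'\le-(1-\bar\xi/\ell)\,\sigma\quad\text{in }\mathcal S .
\]
On the side $w=\bar w$ we have $w'\le h(\bar w,\bar\xi)=0$. On the side $w=-d$ we have $w'>0$ by \eqref{ext}. The solution therefore stays in $\mathcal S$ for all $Z\ge\bar Z$, and $\sigma\to0$. Since
\[
w'=-\frac{w(r-w)}{1-w}+O(\sigma^2),
\]
also $w\to0$.

The linearization at $(w,\sigma)=(0,0)$ is $-r\,\mathrm{Id}$. Hence $w$, $\sigma$, $\xi+\ell(r-1)$ and all their $Z\partial_Z$-derivatives are $O(Z^{-r})$, and the equation for $\sigma$ gives $\sigma\sim Z^{-r}$. This proves (i) and completes (iii).

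In all three regions, $|w|$ and $|\xi|$ are bounded by a constant depending only on $d$ and $p$. So is $w'=h$. By \eqref{derprof},
\[
\nabla^2\Phi_0=\frac1{2r}\Bigl(w\,\mathrm{Id}+w'\,\frac{y\otimes y}{Z^2}\Bigr),
\]
and (ii) follows.
\end{proof}

\section{Approximate solutions}\label{sec:approx}

In this section, we correct the profile to high order. For $\nu\ge0$ write $\hat\nu=\nu-1+\frac2r$. Linearizing the leading terms of \eqref{Rss} in the direction $t^\nu(\Phi,L)$ gives the system
\begin{align}
\hat\nu\Phi+\frac{w-1}r\Phi'+\frac{Z^2\sigma^2}{2r^2}L&=g_1,\label{lin1}\\
\nu L+\frac{w-1}rL'+\frac2{Z^2}\bigl(\Phi''+(d-2+\xi)\Phi'\bigr)&=g_2.\label{lin2}
\end{align}

\begin{lemma}[Linearized profile equation]\label{lem:linprof}
Given $k\ge3$, the following holds for all $r<r_*$ sufficiently close to $r_*$ and all $\nu$ with $\hat\nu>0$. If $g_1\in S_k^{r\hat\nu-r}$ and $g_2\in S_k^{r\nu-r}$, then \eqref{lin1}--\eqref{lin2} has a solution $\Phi\in S_{k-1}^{r\hat\nu}$, $L\in S_{k-1}^{r\nu}$ that depends linearly on $(g_1,g_2)$.
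\end{lemma}

\begin{proof}
Use Proposition~\ref{prop:profile} with $k+2$ in place of $k$. We define $L$ by \eqref{lin1} and insert it in \eqref{lin2}. Since $(Z^2\sigma^2)'=\frac2\ell\xi Z^2\sigma^2$, the result is
\begin{equation}\label{scalar}
D\,\Phi''+B_1\Phi'+B_0\Phi=G,
\end{equation}
where
\begin{align*}
B_1&=\sigma^2(d-2+\xi)+(1-w)(r\nu+r\hat\nu+w')+\tfrac2\ell(1-w)^2\xi,\\
B_0&=-r\hat\nu\bigl(r\nu+\tfrac2\ell(1-w)\xi\bigr),\\
G&=\tfrac12Z^2\sigma^2g_2-r\bigl[r\nu g_1+(w-1)(g_1'-\tfrac2\ell\xi g_1)\bigr].
\end{align*}

Near the origin, division by $D\sim Z^{-2}$ puts \eqref{scalar} in the form
\[
\Phi''+\bigl(d-2+O(Z^2)\bigr)\Phi'+O(Z^2)\Phi=O(Z^2),
\]
with coefficients analytic in $Z^2$. The indicial roots are $0$ and $2-d$, so Frobenius' method gives a unique solution analytic in $Z^2$ with $\Phi(0)=0$. It extends to $(0,Z_1)$, where the equation is regular.

At $Z_1$, Proposition~\ref{prop:profile}(iii) shows that every term of $B_1$ is positive. With $z=\log(Z/Z_1)$, equation \eqref{scalar} has the form treated in Lemma~\ref{lem:ode}(iii), with
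\[
\kappa(0)=\frac{B_1(Z_1)}{|D'(Z_1)|}\ge\frac{(d-2)(1-w_1)^2}{|D'(Z_1)|}.
\]
This tends to infinity as $r\uparrow r_*$, uniformly in $\nu$. Since $G\in C^{k-1}$, the solution extends across $Z_1$ as a $C^k$ function, and then to $(0,\infty)$. Consequently $L\in C^{k-1}$.

For large $Z$, write $\Phi'=Z^{r\hat\nu}a_1$ and $L=Z^{r\nu}a_2$. Recall that $w,\sigma=O(Z^{-r})$ and $r\nu-r\hat\nu=r-2$. The derivative of \eqref{lin1}, together with \eqref{lin2}, gives
\[
(a_1,a_2)'=O(Z^{-r})\,(a_1,a_2)+O(Z^{-r}),
\]
where the bounds on the coefficients hold for $k-1$ derivatives. Thus $a_1$, $a_2$ and their first $k-1$ derivatives in $\log Z$ are bounded. Finally, \eqref{lin1} gives $\Phi=O(Z^{r\hat\nu})$, because $\hat\nu\ne0$.
\end{proof}

\begin{proposition}[Approximate solution]\label{prop:approx}
Let $K\ge d$, $n\ge3$ and $k\ge4$ be integers. For all $r<r_*$ sufficiently close to $r_*$, there are $t_0>0$ and real radial functions $\phi,L$ on $(0,t_0]\times\R^d$, of class $C^1$ in $t$, such that:
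\begin{enumerate}
\item[(i)] $R_1,R_2=O_k(t^n\jb x^{-2n})$.
\item[(ii)] $\phi=O_k(\varrho^{2-r})$, $\nabla L=O_{k-1}(\varrho^{-1}\jb x^{-1})$, and $e^{L/2}\sim\varrho^{-\ell(r-1)/2}\jb x^{-K}$.
\item[(iii)] $|\nabla^2\phi|\le2C_0/t$.
\item[(iv)] $L=-\ell(1-\frac1r)\log t+L_0(y)+O(\varrho^{c})$ for $|x|\le1$, with $c>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: expansion near the singularity.} Let $M=2n+3$, and let $\mathcal I$ be the set of numbers $j_1\mu_1+j_2\mu_2\le M$ with integers $j_1,j_2\ge0$. Its cardinality is bounded for $r$ near $r_*$. By \eqref{mu}, $\hat\nu>0$ for all nonzero $\nu\in\mathcal I$. In \eqref{ansatz} we take
\[
\widetilde\Phi=\sum_{\nu\in\mathcal I}t^\nu\Phi_\nu(y),\qquad\widetilde L=\sum_{\nu\in\mathcal I}t^\nu L_\nu(y).
\]
For $\nu>0$, the coefficient of $t^\nu$ in \eqref{Rss} vanishes when $(\Phi_\nu,L_\nu)$ solves \eqref{lin1}--\eqref{lin2} with sources built from the earlier terms. Here $g_2$ is a linear combination of the terms $\nabla\Phi_{\nu_1}\cdot\nabla L_{\nu_2}$, and $g_1$ is a linear combination of
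\[
\nabla\Phi_{\nu_1}\cdot\nabla\Phi_{\nu_2},\qquad f_0\prod L_{\nu_i},\qquad\Delta L_{\nu_1},\qquad\nabla L_{\nu_1}\cdot\nabla L_{\nu_2},\qquad\lambda f_0^\theta\prod L_{\nu_i}.
\]
The indices add up to $\nu$, except that they add up to $\nu-\mu_1$ in the third and fourth of these terms, and to $\nu-\mu_2$ in the last. The two products involve only positive indices.

We now count degrees of growth in $y$. The functions $\nabla\Phi_\nu$, $\nabla L_\nu$ and $f_0$ have degrees $r\nu+1-r$, $r\nu-1$ and $2-2r$. Also $r\mu_1=2r-4$ and $r\mu_2=(2r-2)(1-\theta)$. Hence $g_1$ has degree $r\nu+2-2r=r\hat\nu-r$, and $g_2$ has degree $r\nu-r$.

Lemma~\ref{lem:linprof} thus applies recursively, with a loss of at most three derivatives at each step. For $r$ close enough to $r_*$, we obtain
\[
\Phi_\nu\in S^{r\hat\nu}_{k_1+2},\qquad L_\nu\in S^{r\nu}_{k_1+2}\qquad(0<\nu\in\mathcal I),\qquad\text{where }k_1=k+2n .
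\]
These functions are polynomials in $\lambda$, so their bounds are uniform for $|\lambda|\le1$.

Denote the resulting pair \eqref{ansatz} by $(\phi_{\rm in},L_{\rm in})$. On $\{|x|\le2\}$, the terms of index $\nu>0$ contribute $O_{k_1+2}(\varrho^{2-r+r\nu})$ to $\phi_{\rm in}$ and $O_{k_1+2}(\varrho^{r\nu})$ to $L_{\rm in}$. In particular, they are bounded in $L_{\rm in}$, so the exponentials may be expanded by Taylor's formula. The same count of degrees then shows that the terms of order greater than $M$ satisfy
\[
R_1,R_2=O_{k_1}(\varrho^{\,rM+2-2r})\quad\text{on }\{|x|\le2\}.
\]
Note that $rM+2-2r\ge2+n(2r-2)$.

\emph{Step 2: localization.} Let $\chi$ be a smooth radial cutoff, equal to $1$ on $\{|x|\le1\}$ and to $0$ on $\{|x|\ge2\}$. Put
\[
\phi=\chi\phi_{\rm in},\qquad L=\chi L_{\rm in}-2K(1-\chi)\log|x| .
\]
This pair satisfies (ii), with $k_1+2$ derivatives, and (iv). On $\{1\le|x|\le2\}$, the time derivatives of $\phi_{\rm in}$ and $L_{\rm in}$ are $O_{k_1}(1)$, by \eqref{R12} and Step 1. On $\{|x|\ge2\}$ we have $R_2=0$ and $R_1=O_{k_1}(\jb x^{-2})$, because $K\ge d$. Thus, in terms of the weights
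\[
\omega_j=t^j\varrho^{\,2+(n-j)(2r-2)}\jb x^{-2j-2},\qquad0\le j\le n,
\]
we have $R_1,R_2=O_{k_1}(\omega_0)$ everywhere.

\emph{Step 3: improvement away from the core.} Suppose that $R_1,R_2=O_{k_1-2j}(\omega_j)$ for some $j<n$. We add to $(\phi,L)$ the correction
\[
-\bigl(1-\chi(y)\bigr)\int_0^t(R_1,R_2)(\tau,x)\,d\tau .
\]
Where $|y|\ge1$, we have $\varrho(\tau,x)\sim\varrho(t,x)$ for $\tau\le t$. The correction is therefore $O_{k_1-2j}(t\omega_j)$. Since $t\omega_j\le t\varrho^2\jb x^{-2}$, it preserves (ii) and (iv).

The new residual has two parts. The first consists of $\chi(y)R_i$ and $\partial_t[\chi(y)]\int_0^tR_i\,d\tau$. It is of size $\omega_j$ and is supported in $\{|y|\le2\}$. There $t\varrho^{2-2r}\gtrsim t^{\frac2r-1}\ge1$, so $\omega_j\lesssim\omega_{j+1}$.

The second part is the change in the terms of \eqref{R12} that contain no time derivative. By (ii),
\[
\nabla\phi=O(\varrho^{1-r}\jb x^{-1}),\qquad\nabla L=O(\varrho^{-1}\jb x^{-1}),\qquad f,f^\theta=O(\varrho^{2-2r}\jb x^{-2}),
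\]
with the corresponding bounds on derivatives. As $r>2$, this part has size
\[
t\omega_j\,\varrho^{2-2r}\jb x^{-2}=\omega_{j+1},
\]
with a loss of two derivatives. Hence the new residual is $O_{k_1-2j-2}(\omega_{j+1})$. After $n$ steps we obtain (i).

It remains to check (iii). The leading term of $\phi_{\rm in}$ contributes at most $C_0/t$ on $\{|x|\le1\}$. A term of index $\nu>0$ contributes $O(\varrho^{r\nu-r})=O(t^{\min(\nu,1)-1})$. The cutoff and the corrections of Step 3 contribute $O(1)$. So (iii) holds when $t_0$ is small.
\end{proof}

For $U=e^{L/2+i\phi}$, part (ii) and the inequality $\varrho\ge t^{1/r}$ imply
\begin{equation}\label{Ubounds}
\jb x^{-K}\lesssim|U|\lesssim t^{-\frac\ell2}\jb x^{-K},\qquad\frac{|\nabla U|}{|U|}+f^{\frac12}\lesssim t^{-1+\frac1r}.
\end{equation}
Moreover, if $G=e^{\alpha_1L+i\alpha_2\phi}$ with fixed $\alpha_1,\alpha_2\in\R$, then
\begin{equation}\label{Uder}
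|\partial^\beta G|\lesssim t^{-|\beta|}|G|,\qquad|\beta|\le k .
\end{equation}

\section{Energy estimates and a contraction argument}\label{sec:energy}

In this section, we prove Theorem~\ref{thm:main}. Let $U$ be given by Proposition~\ref{prop:approx}. We decrease $t_0$ whenever necessary. The linearized equation is
\begin{equation}\label{linNLS}
(i\partial_t+\Delta)\eps-DF(U)\eps=g,
\end{equation}
where
\[
DF(U)\eps=(f-\lambda f^\theta)\eps+A\,U\Re(\eps/U),\qquad A=(p-1)(f-\lambda\theta f^\theta).
\]

\subsection{Linear estimates}
The potential in \eqref{linNLS} has size $t^{-2+2/r}$, which is much larger than $1/t$. Nevertheless, the flow grows only like a power of $t$.

\begin{lemma}[Energy estimate]\label{lem:energy}
There is $C_1=C_1(d,p)$ with the following property. Let $0<t_1<t_0$, and let $\eps\in C([t_1,t_0];H^1)$ solve \eqref{linNLS} with $\eps(t_1)=0$. If $\|g(t)\|_{H^1}\le t^a$ with $a\ge C_1+1$, then $\|\eps(t)\|_{H^1}\le t^{a-1}$.
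\end{lemma}

\begin{proof}
Choose $\Lambda=\Lambda(d,p)>0$ so that $A_+:=A+\Lambda\sim1+f$, with constants depending only on $d$ and $p$. Put $\rho=|U|^2$, $\zeta=\eps/U$, and
\[
\mathcal E[\zeta]=\int\rho\bigl(|\nabla\zeta|^2+A_+(\Re\zeta)^2\bigr)dx,\qquad\mathcal N[\eps]^2=\mathcal E[\eps/U]+\|\eps\|_{L^2}^2 .
\]
By \eqref{Ubounds}, for $t_0$ small and all $G\in H^1$,
\begin{equation}\label{equiv}
t\|G\|_{H^1}\le\mathcal N[G]\le t^{-1}\|G\|_{H^1}.
\end{equation}

Let $D_t=\partial_t+2\nabla\phi\cdot\nabla$ and $\mathcal H\zeta=-\rho^{-1}\dv(\rho\nabla\zeta)+A_+\Re\zeta$. By \eqref{res}, equation \eqref{linNLS} becomes
\[
iD_t\zeta=\mathcal H\zeta+q,\qquad q=g/U-R\zeta-\Lambda\Re\zeta .
\]
By density, we may assume in the following computation that $\eps$ and $g$ take values in $H^3$. From \eqref{R12},
\[
\partial_t\rho+2\dv(\rho\nabla\phi)=\rho R_2,\qquad D_tL=R_2-2\Delta\phi .
\]
Therefore
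\begin{align*}
\frac d{dt}\mathcal E[\zeta]={}&\int\rho R_2\bigl(|\nabla\zeta|^2+A_+(\Re\zeta)^2\bigr)dx-4\int\rho\,\nabla^2\phi(\nabla\zeta,\nabla\bar\zeta)\,dx\\
&+\int\rho\,(D_tA)(\Re\zeta)^2dx+2\Re\int\rho\,\mathcal H\zeta\,\overline{D_t\zeta}\,dx .
\end{align*}
We have $|D_tA|\le C(d,p)A_+|D_tL|$. By Proposition~\ref{prop:approx}(i) and (iii), the first three terms are at most $C(d,p)t^{-1}\mathcal E[\zeta]$. In the last term, the contribution of $-i\mathcal H\zeta$ to $D_t\zeta$ vanishes. What remains is at most $2\mathcal E[\zeta]^{1/2}\mathcal E[-iq]^{1/2}$.

Now $\mathcal E[i\Lambda\Re\zeta]\le\Lambda^2\mathcal E[\zeta]$. Also, by \eqref{equiv} and $n\ge3$,
\[
\mathcal E[iR\zeta]^{1/2}\le t^{-1}\|R\eps\|_{H^1}\lesssim t^{n-3}\mathcal N[\eps]\lesssim\mathcal N[\eps].
\]
For the $L^2$ norm, \eqref{linNLS} gives
\[
\frac d{dt}\|\eps\|_{L^2}^2=-2\int\rho A\Re\zeta\Im\zeta\,dx+2\Im\int g\bar\eps\,dx .
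\]
By \eqref{Ubounds}, the first term on the right is $O(t^{-1+1/r})\mathcal N[\eps]^2$.

Every constant that depends on $r$ thus multiplies a factor that is $o(1/t)$. Adding these estimates and using \eqref{equiv}, we get, for $t_0$ small,
\[
\frac d{dt}\mathcal N[\eps]^2\le\frac{2C_1}t\mathcal N[\eps]^2+\frac2t\,\mathcal N[\eps]\,\|g\|_{H^1},\qquad C_1=C_1(d,p).
\]
Hence $\mathcal N[\eps(t)]\le\int_0^t(t/\tau)^{C_1}\tau^{a-1}d\tau\le t^a$, and the claim follows from \eqref{equiv}.
\end{proof}

\begin{lemma}[Higher-order estimate]\label{lem:high}
Suppose that $k\ge J+4$. Put $b=J(J+4)+1$, and let $a\ge C_1+b+2$. If $g\in C((0,t_0];X_J)$ and $\|g(t)\|_{X_J}\le t^a$, then \eqref{linNLS} has a solution $\mathcal Gg\in C((0,t_0];X_J)$, real-linear in $g$, such that
\[
\|\mathcal Gg(t)\|_{X_J}\lesssim t^{a-b}.
\]
\end{lemma}

\begin{proof}
By \eqref{Ubounds} and \eqref{Uder}, the coefficients of $DF(U)$ and their derivatives up to order $J+1$ are $O(t^{-J-3})$. So for $t_1>0$, there is a unique solution $\eps\in C([t_1,t_0];X_J)$ with $\eps(t_1)=0$.

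Let $|\beta|+2|\gamma|=j\le J$. Then $x^\gamma\partial^\beta\eps$ solves \eqref{linNLS} with source
\[
x^\gamma\partial^\beta g+[\Delta,x^\gamma]\partial^\beta\eps+x^\gamma[\partial^\beta,DF(U)]\eps .
\]
The commutators vanish if $j=0$. Otherwise their $H^1$ norms are $O(t^{-J-3}\|\eps\|_{X_{j-1}})$. Lemma~\ref{lem:energy} and induction on $j$ give
\[
\|\eps(t)\|_{X_j}\lesssim t^{a-1-j(J+4)},
\]
uniformly in $t_1$.

The difference of the solutions that start at $t_1<t_2$ has source $g\mathbf 1_{[t_1,t_2]}$, whose norm is at most $t_2t^{a-1}$. By the same estimate, the solutions converge as $t_1\to0$. We let $\mathcal Gg$ be their limit.
\end{proof}

\subsection{The nonlinear term}
Set
\[
N(\eps)=F(U+\eps)-F(U)-DF(U)\eps,\qquad J=4K+2d+1 .
\]
Then $\frac{J+1}2+d+2K\le J$, so Sobolev embedding and \eqref{Ubounds} give
\begin{equation}\label{sob}
\|U^{-1}\partial^\beta G\|_{L^\infty}\lesssim\|\jb x^K\partial^\beta G\|_{L^\infty}\lesssim\|G\|_{X_J},\qquad|\beta|\le\tfrac{J+1}2 .
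\end{equation}

\begin{lemma}\label{lem:nonlin}
Suppose that $k\ge J+4$ and $\|\eps_1\|_{X_J},\|\eps_2\|_{X_J}\le t\le t_0$. Then
\[
\|N(\eps_1)-N(\eps_2)\|_{X_J}\lesssim t^{-J-3}\bigl(\|\eps_1\|_{X_J}+\|\eps_2\|_{X_J}\bigr)\|\eps_1-\eps_2\|_{X_J}.
\]
\end{lemma}

\begin{proof}
By \eqref{sob}, $|\eps_i/U|\le\frac12$ when $t_0$ is small. Each of the two powers in $F$ is homogeneous, and is smooth on the disc $\{|z-1|\le\frac12\}$. So $N(\eps_1)-N(\eps_2)$ is a combination of averages, over $0\le s\le1$, of terms
\[
f^\vartheta\,U\,\mathcal B\Bigl(\frac{\eps_s}U\Bigr)\Bigl[\frac{\eps_s}U,\frac{\eps_1-\eps_2}U\Bigr],\qquad\vartheta\in\{1,\theta\}.
\]
Here $\eps_s=s\eps_1+(1-s)\eps_2$, and $\mathcal B$ is a smooth function with values in real-bilinear maps.

Apply $\partial^\beta$ with $|\beta|\le J+1$. By \eqref{Ubounds} and \eqref{Uder}, the result is bounded by a sum of terms
\[
t^{-J-3}\,|U|\prod_{i=1}^I\frac{|\partial^{\beta_i}e_i|}{|U|},\qquad I\ge2,\quad\sum_i|\beta_i|\le|\beta|,
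\]
where $e_1=\eps_1-\eps_2$ and the other $e_i$ equal $\eps_s$. We multiply the factor with the most derivatives by $|U|$ and by the weight $x^\gamma$, and estimate it in $L^2$. Every other factor has at most $\frac{J+1}2$ derivatives and is estimated by \eqref{sob}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We choose the parameters in the following order:
\begin{gather*}
K=m+d,\qquad J=4K+2d+1,\qquad k=J+4,\qquad b=J(J+4)+1,\\
a=\lceil C_1\rceil+b+J+4,\qquad n=2a+J+d .
\end{gather*}
Since $C_1$ does not depend on $r$, these integers depend only on $m$, $d$ and $p$. Only now do we choose $r_m$, so that Proposition~\ref{prop:approx} applies for all $r\in(r_m,r_*)$. Fix such an $r$.

Suppose first that $|\lambda|\le1$. By Proposition~\ref{prop:approx}(i), \eqref{Ubounds} and \eqref{Uder},
\[
\|RU\|_{X_J}\lesssim t^{n-\frac\ell2-J-1}\le t^{2a-1}.
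\]
In view of \eqref{res}, the function $v=U+\eps$ solves \eqref{NLS} provided that
\[
\eps=\mathcal G\bigl(N(\eps)-RU\bigr).
\]
Consider the radial functions $\eps\in C((0,t_0];X_J)$ with $\sup_tt^{-a}\|\eps(t)\|_{X_J}\le1$. By Lemma~\ref{lem:nonlin}, the source $N(\eps)-RU$ is $O(t^{2a-J-3})$ in $X_J$. By Lemma~\ref{lem:high}, its image under $\mathcal G$ is $O(t^{2a-J-3-b})=O(t^{a+1})$. The same two lemmas show that the Lipschitz constant of this map is $O(t_0)$. For $t_0$ small it is a contraction, and we let $\eps$ be its fixed point.

Then $v\in C((0,t_0];H^m)$ and $|x|^mv(t)\in L^2$. By \eqref{sob}, $v=U(1+O(t^a))$. Put $P=e^{L_0/2}=f_0^{\ell/4}$, so that $P\sim\jb y^{-\ell(r-1)/2}$. By Proposition~\ref{prop:approx}(iv),
\[
t^{\frac\ell2(1-\frac1r)}|v(t,t^{1/r}y)|\to P(y)\qquad(t\to0),
\]
locally uniformly in $y$. The convergence is uniform, because Proposition~\ref{prop:approx}(ii) bounds the left-hand side by a multiple of $\jb y^{-\ell(r-1)/2}+t^{\frac\ell2(1-\frac1r)}$.

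The solution $u(t)=\overline{v(t_0-t)}$ therefore satisfies (ii) with $T=t_0$, and it blows up at $T$. The lower bound in (iii) follows from (ii) and the embedding $\dot H^{s_c}\subset L^{2d/\ell}$. Conservation of mass and energy bounds $\|u(t)\|_{H^1}$.

It remains to treat all $\lambda$ and to make the data small. In the construction above, $t_0$ and the bound on $\|u(0)\|_{H^1}$ are uniform for $|\lambda|\le1$. Given $\lambda\in\R$ and a small $\delta>0$, let $u$ be the solution just constructed for the coefficient $\delta^{2(1-\theta)}\lambda\in[-1,1]$. Then
\[
u_\delta(t,x)=\delta^{-\ell/2}u(\delta^{-2}t,\delta^{-1}x)
\]
solves \eqref{NLS} with coefficient $\lambda$. It satisfies (ii) and (iii), with a rescaled $P$. Finally, $\|u_\delta(0)\|_{H^1}\lesssim\delta^{s_c-1}$, which is at most $\eta$ for $\delta$ small.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:odd}]
The right-hand side of \eqref{hyp} is decreasing in $d$. It is less than $9$ for $d=5$, less than $5$ for $d=6$, and less than $3$ for $d=8$. Apply Theorem~\ref{thm:main} with $m\ge s$. By part (iii), the solution is unbounded in $H^s$ on the finite interval $[0,T)$.
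\end{proof}

\appendix

\section{Regularity at a singular point}\label{app}

Here we prove the lemma that was used to cross the sonic point. Let $I$ be an open interval containing $0$.

\begin{lemma}\label{lem:ode}
\begin{enumerate}
\item[(i)] Let $k\ge0$ and $\kappa,g\in C^k(I)$, with $\kappa(0)>k$. Every solution of $z\,a_z=\kappa a+g$ on $I\setminus\{0\}$ extends to a function in $C^k(I)$.
\item[(ii)] Let $\mathcal F$ be smooth near $(0,a_0)$, with $\partial_a\mathcal F(0,a_0)>k$. Every solution of $z\,a_z=\mathcal F(z,a)$ on a punctured neighborhood of $0$ that tends to $a_0$ as $z\to0$ is $C^k$ near $0$.
\item[(iii)] Let $k\ge1$ and $\kappa,\gamma,g\in C^k(I)$, with $\kappa(0)>k$. Every solution of
\[
z\,\Phi_{zz}=\kappa\Phi_z+\gamma\Phi+g
\]
on $I\cap\{z<0\}$ extends to a solution in $C^{k+1}(I)$. The extension can be chosen linear in $(\Phi,g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
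(i) With $z=\pm e^{-s}$, the equation becomes $a_s=-\kappa a-g$. So $a\to-g(0)/\kappa(0)$ from both sides, which is the case $k=0$. For $k\ge1$, induction gives $a\in C^{k-1}$. Moreover,
\[
z(a_z)_z=(\kappa-1)a_z+\kappa_za+g_z .
\]
By induction again, $a_z$ extends to a function in $C^{k-1}$, and hence $a\in C^k$.

(ii) Differentiation gives $z(a_z)_z=(\partial_a\mathcal F-1)a_z+\partial_z\mathcal F$. If $a\in C^j$ with $0\le j<k$, part (i) shows that $a_z\in C^j$. We conclude by induction on $j$.

(iii) Choose $z_0>0$ such that $\kappa\ge1$ and $z_0|\gamma|\le\frac14$ on $[-z_0,z_0]$. For a solution on either side of $0$, the substitution used in (i) gives
\[
\sup|\Phi_z|\le|\Phi_z(\pm z_0)|+\sup|\gamma\Phi+g|,\qquad\sup|\Phi-\Phi(\pm z_0)|\le z_0\sup|\Phi_z|.
\]
The suprema are taken over any compact interval between $\pm z_0$ and $0$ with endpoint $\pm z_0$. These inequalities bound $\Phi$ and $\Phi_z$, so $\Phi$ has a one-sided limit at $0$.

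For the homogeneous solution on the right with $\Phi(z_0)=1$ and $\Phi_z(z_0)=0$, they give $|\Phi-1|\le\frac13$. Its limit is therefore nonzero. Add a multiple of it to the inhomogeneous solution with zero Cauchy data at $z_0$, so that the limit equals that of the given solution on the left. This extension is continuous and is linear in the data.

Finally, apply (i) to $a=\Phi_z$, with source $\gamma\Phi+g$. If $\Phi\in C^j$ with $j\le k$, we obtain $\Phi\in C^{j+1}$. Hence $\Phi\in C^{k+1}$.
\end{proof}

\end{document}
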